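\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Unbounded convex functions and amenable groups\\ in non-Riemannian nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
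\maketitle

\begin{abstract}
We consider proper metric spaces with conical bicombings, a class containing the proper $\CAT(0)$, Busemann and injective spaces. We first replace the gradient flow of an unbounded convex function by a semi-contraction that descends at the optimal asymptotic rate. Using such maps, we extend the Adams--Ballmann theorem to the whole class: an amenable group of isometries preserving the bicombing fixes a point at infinity or preserves an isometric copy of a finite-dimensional normed space. We also prove that, if a group acts geometrically on such a space and preserves the bicombing, then all its amenable subgroups are finitely generated and virtually abelian. This applies to all Helly groups, and in particular to Garside groups.
\end{abstract}

\section{Introduction}

This article concerns the descent of convex functions to infinity, and what it says about groups of isometries. Ohta \cite{Oh} proved that a Lipschitz convex function with negative asymptotic slope on a proper, geodesic Gromov hyperbolic space has a unique steepest direction at infinity, to which the proximal point algorithm converges. For $\CAT(0)$-spaces, results of this kind are due to Karlsson--Margulis \cite{KM}, Caprace--Lytchak \cite{CL} and Hirai--Sakabe \cite{HS}. With non-Riemannian geometries in view, Ohta asked for a theory covering both $\CAT(0)$-spaces and Gromov hyperbolic spaces, and for one that applies to discrete groups \cite[\S 4.3, (C) and (A)]{Oh}.

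In $\CAT(0)$ geometry, a principal use of the steepest direction is that it is fixed by the symmetries of the function. In \cite{CL} this leads to the theorem of Adams--Ballmann \cite{AB}: \emph{an amenable group of isometries of a proper $\CAT(0)$-space fixes a point at infinity or preserves a Euclidean subspace}. (The case of Hadamard manifolds is due to Burger--Schroeder \cite{BS}.) A well known consequence is that amenable subgroups of $\CAT(0)$ groups are virtually abelian. Our aim is to establish these results without any Riemannian hypothesis.

A \emph{conical bicombing} $\sigma$ on a metric space $(X,d)$ selects, for all $x,y \in X$, a constant speed minimal geodesic $\sigma_{xy}\colon [0,1] \lra X$ from $x$ to $y$ in such a way that
\begin{equation}\label{eq:con}
d\bigl( \sigma_{xy}(t),\sigma_{x'y'}(t) \bigr) \le (1-t)d(x,x') +td(y,y')
\end{equation}
always holds (see Descombes--Lang \cite{DL1}). Such bicombings exist on $\CAT(0)$-spaces and on normed spaces, and every hyperbolic group acts geometrically on a proper space carrying one (Example~\ref{ex:bic}). We write $\Aut(X,\sigma)$ for the group of isometries $g$ with $g \circ \sigma_{xy}=\sigma_{gx\,gy}$ for all $x,y$. As in \cite{Oh}, $\del X$ is the set of geodesic rays modulo bounded distance. A \emph{flat} is a subset isometric to a finite-dimensional normed space, possibly a point.

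\begin{theorem}[Invariant flats]\label{th:main}
Let $(X,d)$ be a proper metric space with a conical bicombing $\sigma$, and $\Gamma \subset \Aut(X,\sigma)$ be an amenable group.
\begin{enumerate}[{\rm (i)}]
\item\label{it:AB}
The group $\Gamma$ fixes a point of $\del X$ or preserves a flat in $X$.
\item\label{it:lim}
Suppose that $\Gamma$ is countable and lies in a closed subgroup $G \subset \Aut(X,\sigma)$ acting cocompactly. Then there are $g_k \in G$ such that $\rho(\gamma):=\lim_{k \to \infty} g_k \gamma g_k^{-1}$ exists for every $\gamma \in \Gamma$, and $\rho(\Gamma)$ preserves a flat in $X$.
\end{enumerate}
\end{theorem}

Part \eqref{it:lim} applies even when $\Gamma$ fixes a point at infinity. It gives the algebraic counterpart of \eqref{it:AB}. An isometric action of a discrete group is called \emph{geometric} if it is proper and cocompact.

\begin{theorem}[Amenable subgroups]\label{th:group}
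Let a group $G$ act geometrically on a proper metric space, preserving a conical bicombing. Then every amenable subgroup of $G$ is finitely generated and virtually abelian, and preserves a flat.
\end{theorem}

This covers groups acting geometrically on proper Busemann spaces or proper injective spaces, and hence all Helly groups and Garside groups. In particular, these groups contain no finitely generated group of intermediate growth and no infinite amenable torsion group.

The closest earlier result in this setting is the flat torus theorem of Descombes--Lang \cite{DL2}, which provides an invariant flat for a free abelian subgroup of finite rank when the bicombing is also \emph{consistent} (closed under taking subsegments). Polycyclic subgroups were known to be virtually abelian by the theory of semihyperbolic groups \cite{AlB}. We refer to \cite{Ba,GV,Ka} for fixed point theorems and invariant horofunctions under conditions like \eqref{eq:con}. To our knowledge, Theorems~\ref{th:main} and \ref{th:group} are new both for Busemann spaces and for injective spaces.

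The $\CAT(0)$ proofs rely on angles, on product decompositions, and on the fact that nearest point projections and gradient flows are \emph{semi-contractions} ($1$-Lipschitz maps). These tools are lost already in normed spaces (see \cite{Onc,OS} for gradient flows), where the proximal point algorithm need not even select a direction (Example~\ref{ex:prox}). Our starting point is that a different discrete-time flow retains the contraction property. A function $f$ is \emph{$\sigma$-convex} if $f(\sigma_{xy}(t)) \le (1-t)f(x)+tf(y)$ for all $x,y,t$.

\begin{proposition}[Descent by a semi-contraction]\label{pr:desc}
Let $X,\sigma,\Gamma$ be as in Theorem~$\ref{th:main}$, with $X$ unbounded, and let $o \in X$. Let $f\colon X \lra \R$ be a Lipschitz $\sigma$-convex function such that $f \circ \gamma -f$ is constant for each $\gamma \in \Gamma$, and assume
\[ \alpha:=-\liminf_{d(o,x) \to \infty} \frac{f(x)}{d(o,x)} >0. \]
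Then there is a $\Gamma$-equivariant semi-contraction $\phi\colon X \lra X$ such that
\[ d\bigl( x,\phi^k(x) \bigr)=k, \qquad f\bigl( \phi^k(x) \bigr) \le f(x)-\alpha k \]
for all $x \in X$ and $k \in \N$. All orbits of $\phi$ lie on rays representing one point $v_* \in \del X$. This point is fixed by $\Gamma$, and $f(\xi(t))/t \to -\alpha$ along every ray $\xi$ representing it.
\end{proposition}

To prove Theorem~\ref{th:main}, we retract $X$ onto a subspace on which every equivariant semi-contraction is an isometry. This use of a minimal idempotent is borrowed from the theories of nonexpansive retracts \cite{Br} and injective envelopes \cite{Ha}. The key step (Lemma~\ref{lm:inv}) is that, on such a subspace, a \emph{random} semi-contraction with bounded displacement and $\Gamma$-invariant law is an invertible isometry. These isometries generate a vector group. If its orbits were not uniformly close to each other, we would find an unbounded convex function invariant under the group, and a descent map for this function inside the group, which is absurd.

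\begin{remark}[On amenability]
Groups are regarded as discrete when we speak of amenability. The proofs of Theorem~\ref{th:main}\eqref{it:AB} and Proposition~\ref{pr:desc} apply unchanged if $\Gamma$ is amenable in the compact-open topology, since all the actions used there are continuous.
\end{remark}

Section~\ref{sc:pre} reviews bicombings and barycenters. In Section~\ref{sc:cvx} we construct descent maps and prove Proposition~\ref{pr:desc}. Theorems~\ref{th:main} and \ref{th:group} are proved in Section~\ref{sc:flat}.

\section{Preliminaries for conical bicombings}\label{sc:pre}

A metric space is \emph{proper} if its closed balls are compact. Spaces of maps carry the topology of locally uniform convergence. For semi-contractions of a proper space, this agrees with pointwise convergence, and composition is continuous. We often write $\phi\psi$ for $\phi \circ \psi$.

\subsection{Examples}

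\begin{example}\label{ex:bic}
In each of the following spaces there is a conical bicombing preserved by all isometries.
\begin{enumerate}[(a)]
\item
In $\CAT(0)$-spaces, and more generally in Busemann spaces, take the unique geodesics. In normed spaces, take the line segments.
\item
For injective (hyperconvex) metric spaces, such a bicombing is constructed in \cite[Proposition~3.8]{La}.
\item
The injective hull of a locally finite Helly graph is proper and lies within bounded distance of the graph \cite{CCGHO}. Thus every \emph{Helly group}, that is, every group acting geometrically on such a graph, satisfies the hypothesis of Theorem~\ref{th:group}. Helly groups include hyperbolic groups \cite{CCGHO,La}, as well as weak Garside groups of finite type and Artin groups of FC-type \cite{HO}.
\end{enumerate}
\end{example}

\subsection{Barycenters}

Let $\cP_c(Y)$ be the set of compactly supported Borel probability measures on a proper metric space $Y$, with the $L^1$-Wasserstein distance $W_1$. A \emph{barycenter map} is a map $b\colon \cP_c(Y) \lra Y$ such that
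\begin{equation}\label{eq:bar}
b(\delta_y)=y, \qquad d\bigl( b(\mu),b(\nu) \bigr) \le W_1(\mu,\nu).
\end{equation}
A Lipschitz function $f$ is \emph{$b$-convex} if $f(b(\mu)) \le \int f \,\dd\mu$ for every finitely supported $\mu$. By approximation, the inequality then holds on $\cP_c(Y)$. We use the following form of a construction of Es-Sahib--Heinich \cite{EH} and Navas \cite{Na}.

\begin{theorem}[\cite{Ba,De}]\label{th:bar}
A proper metric space $X$ with a conical bicombing $\sigma$ has a barycenter map $\beta$ such that $\beta(g_* \mu)=g\beta(\mu)$ for all $g \in \Aut(X,\sigma)$.
\end{theorem}

\begin{remark}[Jensen's inequality]\label{rm:Jen}
The map $\beta$ is built as follows. Let $\beta_2(x,y)$ be the common limit obtained by iterating $(x,y) \mapsto (\sigma_{xy}(1/2),\sigma_{yx}(1/2))$. Let $\beta_n(x_1,\ldots,x_n)$ be the common limit obtained by repeatedly replacing all the entries, each by $\beta_{n-1}$ of the others. Then $\beta(n^{-1}\sum_i \delta_{x_i})$ is the limit, as $k \to \infty$, of $\beta_{kn}$ applied to $k$ copies of the tuple. By induction on $n$, none of these steps increases the mean value of a $\sigma$-convex function. Hence every Lipschitz $\sigma$-convex function is $\beta$-convex.
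\end{remark}

\subsection{Averaging semi-contractions}

A group $\Gamma$ is \emph{amenable} if each of its actions by affine homeomorphisms on a nonempty compact convex subset of a locally convex space has a fixed point. In particular, each action by homeomorphisms on a nonempty compact metric space has an invariant probability measure.

Let $\Gamma$ act isometrically on a proper space $Y$ with an equivariant barycenter map $b$. For $r \ge 0$, set
\[ \cL_r(Y):=\{ \phi\colon Y \lra Y \mid \phi \text{ is a semi-contraction},\ d(y,\phi(y)) \le r \text{ for all } y \}. \]
This is compact and metrizable by the Arzel\`a--Ascoli theorem, and $\Gamma$ acts on it by conjugation. For a probability measure $m$ on $\cL_r(Y)$, define
\begin{equation}\label{eq:avg}
\Phi_m(y):=b\bigl( (\ev_y)_* m \bigr), \qquad \text{where } \ev_y(\phi):=\phi(y).
\end{equation}
By \eqref{eq:bar}, we have $d(y,\Phi_m(y)) \le r$ and
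\begin{equation}\label{eq:avg2}
d\bigl( \Phi_m(y),\Phi_m(z) \bigr) \le \int d\bigl( \phi(y),\phi(z) \bigr) \,m(\dd\phi) \le d(y,z),
\end{equation}
so $\Phi_m \in \cL_r(Y)$. If $m$ is $\Gamma$-invariant, then $(\ev_{\gamma y})_* m=\gamma_* (\ev_y)_* m$, and thus $\Phi_m$ is $\Gamma$-equivariant.

\section{Unbounded convex functions}\label{sc:cvx}

\subsection{Descent maps}

We move every point a small fraction of the way toward a distant point where the function is low. The function is allowed to vary in the next lemma, as this will be needed in Section~\ref{sc:flat}.

\begin{lemma}\label{lm:desc}
Let $Y$ be a proper space with a barycenter map $b$, and let $o \in Y$. Let $f_j$ be $L$-Lipschitz $b$-convex functions converging pointwise to $f$. Suppose that there are $p_j \in Y$ with $R_j:=d(o,p_j) \to \infty$ and $f_j(p_j)/R_j \to -\alpha$. Then some $\phi \in \cL_1(Y)$ satisfies $f \circ \phi \le f-\alpha$.
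\end{lemma}

\begin{proof}
For large $j$, put $\phi_j(y):=b((1-R_j^{-1})\delta_y +R_j^{-1}\delta_{p_j})$. This is a semi-contraction, and
\[ d\bigl( y,\phi_j(y) \bigr) \le \frac{d(y,p_j)}{R_j}, \qquad
 f_j\bigl( \phi_j(y) \bigr) \le \Bigl( 1-\frac{1}{R_j} \Bigr) f_j(y) +\frac{f_j(p_j)}{R_j}. \]
The right hand sides tend to $1$ and $f(y)-\alpha$, respectively. Hence a subsequence of $\phi_j$ converges, and its limit has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{pr:desc}$]
The set $Q:=\{ \psi \in \cL_1(X) \mid f \circ \psi \le f-\alpha \}$ is nonempty by Remark~\ref{rm:Jen} and Lemma~\ref{lm:desc} with $f_j=f$. It is compact, and it is $\Gamma$-invariant since each $f \circ \gamma-f$ is constant. Take an invariant probability measure $m$ on $Q$ and put $\phi:=\Phi_m$. Then $\phi$ is equivariant, and $\phi \in Q$ by the $\beta$-convexity of $f$. Thus $f(\phi^k(x)) \le f(x)-\alpha k$.

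Put $a_k:=d(x,\phi^k(x)) \le k$. Since $f$ is Lipschitz, $a_k \to \infty$, and the definition of $\alpha$ gives $f(\phi^k(x)) \ge -(\alpha+o(1))a_k$. It follows that $a_k/k \to 1$. The sequence $a_k$ is subadditive, so $\inf_k a_k/k=1$, and therefore $a_k=k$ for all $k$.

Joining consecutive points of the orbit of $x$ by $\sigma$, we thus obtain a ray $\xi_x$, along which $f(\xi_x(t))/t \to -\alpha$. These rays are mutually asymptotic because $\phi$ is a semi-contraction, and $\gamma \xi_x=\xi_{\gamma x}$. Since $f$ is Lipschitz, the slope is the same along every ray asymptotic to them.
\end{proof}

\subsection{Comparison with the proximal operator}

If $X$ is Gromov hyperbolic, then $v_*$ is the unique direction of negative slope found in \cite[Theorem~1.1]{Oh}. In that case the orbits of $\phi$ and the proximal point algorithm have the same limit. In general, neither the uniqueness nor the convergence of that algorithm survives.

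\begin{example}\label{ex:prox}
Consider $f(x)=-x_1$ on $\R^2$ with the maximum norm, so that $\alpha=1$. Every direction $(1,s)$ with $|s| \le 1$ is steepest. The minimizers of $y \mapsto f(y)+d^2(x,y)/(2\tau)$ are exactly the points $x+\tau(1,s)$ with $|s| \le 1$. A proximal sequence can therefore oscillate between different directions forever. If $\Gamma$ is generated by the reflection in the first axis, one may take $\phi(x)=x+(1,0)$ in Proposition~\ref{pr:desc}.
\end{example}

\section{Invariant flats}\label{sc:flat}

Throughout this section, $X$ is a proper metric space with a conical bicombing $\sigma$, and $\beta$ is given by Theorem~\ref{th:bar}.

\subsection{Rigid retracts}

Let $\Gamma \subset \Aut(X,\sigma)$, and let $S$ be the monoid of $\Gamma$-equivariant semi-contractions of $X$. We call $x_0 \in X$ a \emph{return point} for $\Gamma$ if, for every $\phi \in S$, there is $\psi \in S$ with $\psi\phi(x_0)=x_0$. A nonempty closed $\Gamma$-invariant set $Y \subset X$ is \emph{rigid} if every $\Gamma$-equivariant semi-contraction $Y \lra Y$ is a surjective isometry.

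\begin{lemma}\label{lm:rigid}
If $\Gamma$ has a return point, then there is $e \in S$ such that $e^2=e$ and $Y:=e(X)$ is rigid.
\end{lemma}

\begin{proof}
Let $x_0$ be a return point. The monoid $S_0:=\{ \phi \in S \mid \phi(x_0)=x_0 \}$ is compact, so it has a minimal nonempty closed left ideal $I$. Like every nonempty compact semigroup, $I$ contains an idempotent $e$. The set $Y=e(X)$ is the fixed point set of $e$, and so it is closed and $\Gamma$-invariant.

Let $\phi\colon Y \lra Y$ be an equivariant semi-contraction. Since $\phi e \in S$, there is $\psi \in S$ with $s:=\psi\phi e \in S_0$. We have $s=se \in I$, and minimality gives $S_0 s=I$. Choose $t \in S_0$ with $ts=e$. Then $(et\psi)|_Y$ is an equivariant semi-contraction of $Y$ and a left inverse of $\phi$. A monoid in which every element has a left inverse is a group. Hence $\phi$ is a bijection with $1$-Lipschitz inverse, that is, an isometry.
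\end{proof}

Note that $Y$ is proper and that $b:=e \circ \beta$ is a $\Gamma$-equivariant barycenter map on $Y$. We need not know whether $Y$ is $\sigma$-convex.

\subsection{Translations of a rigid space}

In this subsection $\Gamma$ is amenable, $Y$ is rigid, and $b$ is a $\Gamma$-equivariant barycenter map on $Y$. We abbreviate $\cL_r(Y)$ to $\cL_r$. Let $T_0$ be the union of the supports of all $\Gamma$-invariant probability measures on all the spaces $\cL_r$. It contains $\id_Y$ and is invariant under conjugation by $\Gamma$.

Products of invariant measures are invariant, and their supports are the products of the supports. Moreover, $\supp(\pi_* m)=\pi(\supp m)$ for a continuous map $\pi$ between compact metric spaces. Pushing product measures forward, we see that $T_0$ is closed under composition and under forming the \emph{means}
\begin{equation}\label{eq:mean}
y \,\longmapsto\, b\biggl( \sum_{i=1}^n \lambda_i \delta_{\phi_i(y)} \biggr), \qquad \lambda_i \ge 0, \quad \sum_{i=1}^n \lambda_i=1,
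\end{equation}
of $\phi_1,\ldots,\phi_n \in T_0$, since both operations are continuous and $\Gamma$-equivariant.

\begin{lemma}\label{lm:inv}
The set $T_0$ is a group of surjective isometries of $Y$.
\end{lemma}

\begin{proof}
Let $m$ be an invariant probability measure on $\cL_r$. By rigidity, $\Phi_m$ is a surjective isometry, so equality holds throughout \eqref{eq:avg2}. The integrand there is continuous in $\phi$ and at most $d(y,z)$. Hence every $\phi \in \supp m$ preserves distances. Thus all elements of $T_0$ are isometric embeddings.

Next we show that each $\phi \in \supp m$ has a left inverse in $\cL_r$. Let $U_j$ be a decreasing basis of open neighborhoods of $\phi$ in $\cL_r$. Put $\ve_j:=m(U_j)>0$, and let $m_j$ be the restriction of $m$ to $\cL_r \setminus U_j$. Define
\[ \Theta_j(z,y):=\Phi_m^{-1} \Bigl( b\bigl( \ve_j \delta_z +(\ev_y)_* m_j \bigr) \Bigr). \]
By \eqref{eq:bar},
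\[ d\bigl( \Theta_j(z,y),\Theta_j(z',y') \bigr) \le \ve_j d(z,z') +(1-\ve_j)d(y,y'). \]
Therefore $\Theta_j(z,\cdot)$ has a unique fixed point $\psi_j(z)$, and the same inequality shows that $\psi_j$ is a semi-contraction. Put $w:=\psi_j(\phi(y))$. Comparing $w=\Theta_j(\phi(y),w)$ with $y=\Phi_m^{-1}(b((\ev_y)_* m))$, we obtain
\[ d(w,y) \le \int_{U_j} d\bigl( \phi(y),\chi(y) \bigr) \,m(\dd\chi) +(1-\ve_j)d(w,y). \]
After rearranging and dividing by $\ve_j$, this gives
\[ d\bigl( \psi_j\phi(y),y \bigr) \le \sup_{\chi \in U_j} d\bigl( \phi(y),\chi(y) \bigr) \to 0 \qquad (j \to \infty). \]
A subsequence of $\psi_j$ thus converges to a semi-contraction $\psi$ with $\psi\phi=\id_Y$. It belongs to $\cL_r$, since $d(\psi(z),z)=d(\psi(z),\psi\phi(z)) \le d(z,\phi(z)) \le r$.

Consequently, the compact $\Gamma$-invariant set
\[ \Omega:=\{ (\phi,\psi) \in \supp m \times \cL_r \mid \psi\phi=\id_Y \} \]
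projects onto $\supp m$. The probability measures on $\Omega$ with first marginal $m$ form a compact, convex, $\Gamma$-invariant set. It is nonempty, as one sees by lifting finitely supported approximations of $m$ and taking a weak limit. By amenability it contains an invariant measure $\tilde{m}$.

Given $\phi \in \supp m$, there is $\psi$ with $(\phi,\psi) \in \supp\tilde{m}$. Then $\psi$ lies in the support of the second marginal, so $\psi \in T_0$, and in particular $\psi$ is injective. From $\psi\phi\psi=\psi$ we conclude $\phi\psi=\id_Y$. Hence $\phi$ has an inverse in $T_0$.
\end{proof}

Let $T$ be the set of uniform limits of sequences in $T_0$.

\begin{lemma}\label{lm:vec}
The set $T$ is a group of isometries of $Y$, normalized by $\Gamma$ and closed under the means \eqref{eq:mean}. Every $T$-orbit is a flat.
\end{lemma}

\begin{proof}
Let $\phi \in T_0$, and let $\chi$ be the mean of $\id_Y,\phi,\ldots,\phi^{n-1}$ with equal weights. Then $\chi \in T_0$ is an isometry. The measures defining $\chi(y)$ and $\chi(\phi(y))$ differ by moving mass $1/n$ from $y$ to $\phi^n(y)$. Hence
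\begin{equation}\label{eq:hom}
d\bigl( y,\phi(y) \bigr) =d\bigl( \chi(y),\chi\phi(y) \bigr) \le \frac{d(y,\phi^n(y))}{n} \le d\bigl( y,\phi(y) \bigr).
\end{equation}
The limit of $d(y,\phi^n(y))/n$ does not depend on $y$. Thus $|\phi|:=d(y,\phi(y))$ is independent of $y$, and $|\phi^n|=n|\phi|$.

It follows that $d(\phi(y),\psi(y))=|\phi^{-1}\psi|$ is independent of $y$ and defines a bi-invariant metric on $T_0$, whose completion is $T$. So $T$ is a group of isometries, and the preceding identities, the invariance under $\Gamma$ and the stability under means all pass to $T$ by continuity.

Each orbit map $T \lra Ty$ is an isometry. As $T$ is complete and $Y$ is proper, $T$ is locally compact. The means of $\id_Y$ and $\phi$ form a path between them, so $T$ is connected. By the Freudenthal--Weil theorem \cite[Theorem~16.4.6]{Di}, a connected locally compact group with a basis of conjugation-invariant neighborhoods of the identity is the product of some $\R^n$ and a compact group. The compact factor is trivial here, because $|\phi^k|=k|\phi|$ for $k \in \N$. On $T \cong \R^n$, the function $|\cdot|$ is continuous, symmetric, subadditive, positive away from the origin and homogeneous for positive integers. It is therefore a norm, and the orbits are flats.
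\end{proof}

It remains to find an orbit preserved by $\Gamma$.

\begin{proposition}\label{pr:flat}
Some $T$-orbit in $Y$ is $\Gamma$-invariant.
\end{proposition}

\begin{proof}
For $p \in Y$, the function $h_p:=d(\cdot,Tp)$ is $1$-Lipschitz and $T$-invariant, and $h_{\gamma p}(\gamma y)=h_p(y)$ for $\gamma \in \Gamma$. It is also $b$-convex. Indeed, if $\phi_i(p)$ is a point of $Tp$ nearest to $y_i$, then $b(\sum_i \lambda_i \delta_{\phi_i(p)})$ lies in $Tp$ by Lemma~\ref{lm:vec}, and its distance from $b(\sum_i \lambda_i \delta_{y_i})$ is at most $\sum_i \lambda_i h_p(y_i)$.

Fix $o \in Y$. We claim that $\sup_{p \in Y} h_p(o)<\infty$. Otherwise there are $p_j$ with $R_j:=d(o,p_j)=h_{p_j}(o) \to \infty$. Along a subsequence, $f_j:=h_{p_j}-R_j$ converges to a $T$-invariant $1$-Lipschitz function, and $f_j(p_j)/R_j=-1$. By Lemma~\ref{lm:desc}, the set
\[ Q:=\{ \phi \in \cL_1 \mid f \circ \phi \le f-1 \text{ for some $T$-invariant $1$-Lipschitz function } f \} \]
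is nonempty. It is closed, by the Arzel\`a--Ascoli theorem and the normalization $f(o)=0$. It is $\Gamma$-invariant since $\Gamma$ normalizes $T$. Hence $Q$ carries an invariant probability measure, and so it contains some $\phi \in T_0$. But then $f \circ \phi=f$ for every $T$-invariant $f$, a contradiction.

By the claim, a compact set $K \subset Y$ meets every $T$-orbit. We finish by applying the argument of Brodski\u{\i}--Milman \cite{BM} modulo $T$. Consider the nonempty closed subsets of $Y$ that are invariant under $\Gamma$ and $T$ and contain the barycenters of their finitely supported probability measures. All of them meet $K$, so Zorn's lemma provides a minimal one, $C$. Put
\[ \Delta:=\sup_{y,p \in C} h_p(y)<\infty, \]
and suppose $\Delta>0$. Choose a $(\Delta/2)$-net $y_1,\ldots,y_n$ in $C \cap K$. For each $p \in C$, some $y_i$ satisfies $h_p(y_i) \le \Delta/2$. Thus $b(n^{-1}\sum_i \delta_{y_i})$ belongs to
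\[ C':=\Bigl\{ y \in C \Bigm| h_p(y) \le \Bigl( 1-\frac{1}{2n} \Bigr)\Delta \text{ for all } p \in C \Bigr\}. \]
By the properties of $h_p$, the set $C'$ is again in our family. It differs from $C$ by the definition of $\Delta$, contrary to minimality. Hence $\Delta=0$, and $C$ is a single $T$-orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

By Lemmas~\ref{lm:rigid}, \ref{lm:vec} and Proposition~\ref{pr:flat}, \emph{an amenable subgroup of $\Aut(X,\sigma)$ with a return point preserves a flat}. So it suffices to find return points.

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
\eqref{it:AB}
Fix $o \in X$ and consider the closed set
\[ D:=\{ x \in X \mid d(x,\gamma x) \le d(o,\gamma o) \text{ for all } \gamma \in \Gamma \}. \]
By \eqref{eq:con}, it contains $\sigma_{ox}$ whenever $x \in D$. If $D$ is unbounded, then a sequence of these geodesics, parametrized by arc length, converges to a ray $\xi$ in $D$. Each $\gamma\xi$ is at bounded distance from $\xi$, so $\Gamma$ fixes a point of $\del X$.

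Suppose that $D$ is bounded, hence compact. Every element of $S$ maps $D$ into itself, so $S$ is compact. Among the compact sets $Sx$ with $x \in D$, there is a minimal one, $Sx_0$. Indeed, any point $x$ in the intersection of a chain gives a lower bound $Sx$ for that chain. For $\phi \in S$, minimality yields $S\phi(x_0)=Sx_0 \ni x_0$. Thus $x_0$ is a return point.

\eqref{it:lim}
We repeat this argument, now letting the action vary. Choose a compact set $K \ni o$ with $GK=X$. Let $\mathcal{R}$ be the closure, in the metrizable space $G^{\Gamma}$, of the set of $G$-conjugates of the inclusion $\Gamma \lra G$. Its elements are homomorphisms. Since $\{ g \in G \mid d(o,go) \le r \}$ is compact for every $r$, the nonempty set
\[ P:=\{ (\rho,x) \in \mathcal{R} \times K \mid d(x,\rho(\gamma)x) \le d(o,\gamma o) \text{ for all } \gamma \in \Gamma \} \]
is compact.

For $(\rho,x) \in P$, let $A(\rho,x)$ consist of those $(\rho',x') \in P$ for which some semi-contraction $\chi$ of $X$ satisfies
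\[ \chi(x)=x', \qquad \chi\rho(\gamma)=\rho'(\gamma)\chi \quad \text{for all } \gamma \in \Gamma. \]
This set contains $(\rho,x)$ and is closed by the Arzel\`a--Ascoli theorem. If it contains $(\rho',x')$, then it contains $A(\rho',x')$. As above, we can therefore choose $(\rho,x_0)$ such that $A(\rho,x_0)$ is minimal.

Let $\phi$ be a $\rho(\Gamma)$-equivariant semi-contraction, and take $g \in G$ with $g\phi(x_0) \in K$. The map $g\phi$ shows that $(g\rho g^{-1},g\phi(x_0)) \in A(\rho,x_0)$. By minimality there is a semi-contraction $\chi$ with $\chi g\phi(x_0)=x_0$ and $\chi g\rho(\gamma)g^{-1}=\rho(\gamma)\chi$ for all $\gamma$. Then $\psi:=\chi g$ is $\rho(\Gamma)$-equivariant and $\psi\phi(x_0)=x_0$. Hence $x_0$ is a return point for the amenable group $\rho(\Gamma)$.
\end{proof}

\begin{remark}[Almost fixed points]
In \eqref{it:lim}, suppose that $\Gamma$ is finitely generated and that no subgroup of finite index surjects onto $\Z$. By the Mazur--Ulam theorem, $\rho(\Gamma)$ acts affinely on its flat. Its image in the affine group is virtually solvable by the Tits alternative, and hence finite. So $\rho(\Gamma)$ fixes a point $x$, and $x_k:=g_k^{-1}x$ satisfies $d(x_k,\gamma x_k) \to 0$ for every $\gamma \in \Gamma$.
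\end{remark}

\subsection{Proof of Theorem~\ref{th:group}}

The passage from finitely generated subgroups to arbitrary ones is modeled on the $\CAT(0)$ case (cf.\ \cite[Theorem~II.7.5]{BH}).

\begin{proof}[Proof of Theorem~$\ref{th:group}$]
Let $H \subset G$ be amenable, and assume first that it is finitely generated. The image of $G$ in $\Aut(X,\sigma)$ is discrete, hence closed. When Theorem~\ref{th:main}\eqref{it:lim} is applied to the image of $H$, the conjugates of the generators are eventually constant. So $\rho$ is itself a conjugation, and $H$ preserves a flat $F$.

The action on $F$ is proper, and it is affine by the Mazur--Ulam theorem. It preserves a Euclidean metric, since the linear isometry group of the norm is compact. By Bieberbach's theorems (see \cite[\S\S 5.4, 7.5]{Ra}), $H$ preserves an affine subspace $E \subset F$, of dimension $r$ say, on which it acts with finite kernel as a crystallographic group. The elements acting on $E$ by translations form a normal subgroup $\Lambda$. The quotient $H/\Lambda$ is a finite subgroup of $\mathrm{GL}(r,\Z)$, so its order is at most $3^{r^2}$ by reduction modulo $3$. As $\Lambda$ maps onto $\Z^r$ with finite kernel, $H$ contains $\Z^r$ with finite index.

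It remains to show that every amenable subgroup is finitely generated. Choose a compact set $K$ with $GK=X$, and put $\ell(g):=\lim_{k \to \infty} d(x,g^k x)/k$. This is independent of $x$ and invariant under conjugation. We have three bounds depending only on the action of $G$.
\begin{enumerate}[(a)]
\item
Flats have dimension at most some $n$. Indeed, the unit ball of a $k$-dimensional normed space contains $2^k$ points at mutual distance at least $1/2$, and each unit ball of $X$ can be moved into a fixed compact set.
\item
Point stabilizers have order at most some $N$.
\item
There is $\ve>0$ such that $\ell(g) \ge \ve$ whenever $\ell(g)=d(x,gx)>0$ for some $x$. Indeed, if such a $g$ has $\ell(g) \le 1$, then it is conjugate into the finite set $\{ h \in G \mid d(K,hK) \le 1 \}$.
\end{enumerate}

An amenable subgroup that is not finitely generated contains a strictly increasing sequence $H_1 \subsetneq H_2 \subsetneq \cdots$ of finitely generated subgroups. Let $E_i,r_i,\Lambda_i$ be as above. The ranks $r_i$ are non-decreasing and at most $n$, so we may assume that they all equal $r$. Put $c:=3^{n^2}$. Take a basis of a subgroup $\Z^r \subset H_1$, raise its elements to the power $c!$ to obtain $a_1,\ldots,a_r$, and let $B$ be the group they generate. Then $B \subset \Lambda_i$ for every $i$.

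Since $B \cong \Z^r$ acts properly, its translation vectors form a lattice in $E_i$, with basis vectors of norms $\ell(a_1),\ldots,\ell(a_r)$. Thus each coset of $B$ in $\Lambda_i$ has a representative whose translation vector has norm at most $R:=\sum_j \ell(a_j)$. By (c), distinct translation vectors of $\Lambda_i$ are at least $\ve$ apart. By (b), each is realized by at most $N$ elements. Comparing volumes in $E_i$, we find
\[ [H_i:B] \le cN \biggl( 1+\frac{2R}{\ve} \biggr)^n \]
for all $i$. This is impossible for a strictly increasing sequence.
\end{proof}

\subsection{Further problems}

The following questions are left open.

\begin{enumerate}[(A)]
\item
Properness of $X$ is used in all our compactness arguments. Are finitely generated amenable subgroups still virtually abelian if $G$ only acts metrically properly and coboundedly on a complete space with an invariant conical bicombing? One may also allow an additive error in \eqref{eq:con}, in the spirit of \cite[\S 4.3]{Oh}. Lemma~\ref{lm:inv} rests on an exact equality case and does not cover this situation.
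\item
Does Proposition~\ref{pr:desc} hold without amenability? In $\CAT(0)$-spaces and Gromov hyperbolic spaces, uniqueness makes the steepest direction invariant under every symmetry of $f$.
\item
Does the ray approximation of Karlsson--Margulis \cite{KM} hold, without uniform convexity, for integrable ergodic cocycles with values in $\Aut(X,\sigma)$?
\end{enumerate}

\end{document}
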